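\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\BV}{\mathrm{BV}}

\begin{document}
\begin{frontmatter}
\title{Polynomial tractability and super-polynomial convergence
for the real-time dynamics of fermionic impurity models}
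\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the classical simulation of a finite quantum system, with arbitrary interactions and driving, which is coupled to a fixed number of continuous baths of free fermions. The task is to compute an expectation value at time $T$ within $\eps$. For piecewise analytic spectral densities, the known representations of the bath by auxiliary modes lead to a quasi-polynomial cost. We give a deterministic algorithm of cost
$T^{O(1)}\exp(O(\sqrt{\log T\,\log\eps^{-1}}))$,
uniformly in the temperature. If the spectral densities have only six derivatives away from finitely many singular points, the cost is still polynomial in $T$ and $\eps^{-1}$. For densities which are merely H\"older continuous the problem is BQP-hard. The upper bounds carry Suzuki's weight counting for Walsh coefficients over to sets of auxiliary modes, and combine it with a stability estimate derived from the Pauli principle.
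\end{abstract}
\end{frontmatter}

\section{Introduction}
We are concerned with computing the expectation value
\[
\langle O\rangle_T=\tr\bigl(O\,U(T)\sigma_0U(T)^*\bigr)
\]
in a fermionic impurity model, that is, a finite interacting quantum system coupled linearly to reservoirs of free fermions. The standard example is the Anderson model \cite{And} between two leads. The same kind of computation is the central step of nonequilibrium dynamical mean-field theory \cite{Aoki}. The cost depends on the accuracy $\eps$ and on the time $T$. Direct methods, such as expanding in the coupling or replacing the reservoirs by finite chains, have a cost exponential in $T$.

Many methods have been designed to reach long times. They include hierarchical equations of motion \cite{JZY,HCRM}, inchworm Monte Carlo \cite{CGRM} and tensor network compressions of the influence functional \cite{Ng,TLA}. The evidence for their efficiency is mainly numerical. On the rigorous side, Thoenniss, Vilkoviskiy and Abanin \cite{TVA} showed under analyticity assumptions that a fermionic bath can be replaced by $O(\log^2(T/\eps))$ auxiliary modes. Their numerical compression reaches about $\log T\log\eps^{-1}$ modes, which they suggest is close to optimal; see also \cite{HPCL}. The state space is exponential in the number of modes, so the resulting cost is quasi-polynomial. A polynomial bound was given in \cite{VA} for the Ohmic spin-boson model at zero temperature, where the bath correlations decay like $t^{-2}$. Fermionic correlations decay like $t^{-1}$ at a Fermi edge, and more slowly at a divergence of the spectral density. To our knowledge it has remained open whether the fermionic problem can be solved at a cost polynomial in $T$ and $\eps^{-1}$, even for the Anderson model with a flat band.

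The equilibrium problem is a different one. Bravyi and Gosset \cite{BG} obtained a quasi-polynomial algorithm for the ground energy from the exponential decay of bath occupations. We believe that polynomial bounds for equilibrium quantities have since been announced, and we claim nothing about them.

Our approach comes from numerical integration. Suzuki \cite{Suz}, building on \cite{MY}, uses the fact that a Walsh coefficient of a smooth function of $s$ variables is exponentially small in its Dick weight, the sum of the positions of the nonzero digits of its index. There are $2^{sM}$ indices with $M$ binary digits per coordinate, but a generating function shows that at most $\exp(2\sqrt{sM})$ of them have weight at most $M$. In our setting the coordinates are the $s=O(\log T)$ dyadic time scales. A digit position is the order of a term in an expansion of the bath correlation function, and the digit itself is the occupation number of an auxiliary fermion. With $M=O(\log(T/\eps))$, the count $2^{sM}$ is quasi-polynomial and $\exp(2\sqrt{sM})$ is polynomial.

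Our first aim is to turn this count into an algorithm for piecewise analytic baths, with cost $T^{O(1)}\exp(O(\sqrt{\log T\log\eps^{-1}}))$. Two further ingredients are needed. The usual perturbation bounds \cite{MSHP,HLPZ} measure the correlation function in $L^1$, and in this norm a time scale $\tau$ can contribute a power of $\tau$. We introduce a smaller norm, based on the boundedness of fermionic fields, in which each scale contributes $O(1)$. Moreover, discarding the states of large weight destroys unitarity, so errors could grow exponentially with $T$. We avoid this by imposing the weight restriction along the branches of dyadic trees, with an allowance that increases at each generation.

Our second aim is to find out how much smoothness polynomial tractability requires. We show that six derivatives suffice. In that case we use polynomially many auxiliary modes, so the weight count saves an exponential factor. On the other hand, no H\"older condition of exponent less than one suffices unless $\mathrm{BQP}=\mathrm{P}$.

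Section~\ref{sec:prelim} introduces baths, their smoothness classes and the weight count. Section~\ref{sec:sim} defines the computational problem. The results are stated in Section~\ref{sec:main}. The hardness result is proved in Section~\ref{sec:lower} and the algorithmic results in Section~\ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}
We write $\{A,B\}=AB+BA$ and $\widehat F(u)=\int F(x)e^{\ii xu}\,dx$. The symbol $\Pf(a_{ij})$ denotes the Pfaffian of the antisymmetric matrix with entries $a_{ij}$ for $i<j$. It equals $0$ in odd order and $1$ in order zero. For a Lipschitz function $p$ on an interval we put $\|p\|_{\BV}=\sup|p|+\int|p'|$.

\subsection{Fermionic baths}
A \emph{bath} consists of $r$ leads. Lead $\lambda$ has an integrable spectral density $J_\lambda\ge0$, which vanishes outside $[-1,1]$, and a measurable occupation function $n_\lambda\colon\bR\to[0,1]$.

We use the Araki--Wyss representation \cite{AW}. It provides a Hilbert space $\cH_B$, a unit vector $\Psi$, a self-adjoint unitary $P_B$ with $P_B\Psi=\Psi$, and operators $c_\lambda(f)$ which are antilinear in $f\in L^2(\bR)$ and anticommute with $P_B$. They satisfy
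\[
\{c_\lambda(f),c_{\lambda'}(g)\}=0,\quad
\{c_\lambda(f),c_{\lambda'}(g)^*\}=\delta_{\lambda\lambda'}\textstyle\int\bar fg,\quad
\|c_\lambda(f)\|=\|f\|_2 .
\]
A \emph{field} is a linear combination of these operators and their adjoints. With $\langle B\rangle=\langle\Psi,B\Psi\rangle$, fields obey Wick's formula
\begin{equation}\label{eq:wick}
\langle B_1\cdots B_k\rangle=\Pf(\langle B_iB_j\rangle).
\end{equation}
Put $c_\lambda^-(t)=c_\lambda(e^{\ii xt}\sqrt{J_\lambda})$ and $c_\lambda^+(t)=c_\lambda^-(t)^*$. Among these fields, the only pair expectations which can be nonzero are
\begin{equation}\label{eq:pairs}
\begin{split}
\langle c^+_\lambda(t)c^-_\lambda(t')\rangle&=\widehat F(t-t')\quad\text{with }F=J_\lambda n_\lambda,\\
\langle c^-_\lambda(t')c^+_\lambda(t)\rangle&=\widehat F(t-t')\quad\text{with }F=J_\lambda(1-n_\lambda).
\end{split}
\end{equation}

On trace class operators on $\cH_B$ we define, for a field $B$,
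\[
\Theta\sigma=P_B\sigma P_B,\qquad \sL(B)\sigma=B\sigma,\qquad \sR(B)\sigma=(\Theta\sigma)B .
\]
We call $\sL(B)$ and $\sR(B)$ \emph{field maps}. They anticommute with $\Theta$, and
\begin{equation}\label{eq:anti}
\begin{gathered}
\{\sL(B),\sR(B')\}=0,\\
\{\sL(B),\sL(B')\}=-\{\sR(B),\sR(B')\}=\{B,B'\}\in\bC .
\end{gathered}
\end{equation}
Let $\sigma_B$ be the projection onto $\Psi$, and write $\langle Y\rangle=\tr(Y\sigma_B)$ for a map $Y$. The following form of Wick's formula is well known; see for instance \cite{HLPZ}.

\begin{lemma}\label{lem:wick}
Field maps satisfy $\langle Y_1\cdots Y_k\rangle=\Pf(\langle Y_iY_j\rangle)$.
\end{lemma}
\begin{proof}
Exchanging an $\sL$ with an adjacent $\sR$ changes the sign of both sides. It is therefore enough to treat $\sR(B_p)\cdots\sR(B_1)\sL(B'_1)\cdots\sL(B'_q)$ with $p+q$ even. Its expectation is $(-1)^{p+p(p-1)/2}\langle B_1\cdots B_pB'_1\cdots B'_q\rangle$. Apply \eqref{eq:wick} to $-B_1,\dots,-B_p,B_1',\dots,B_q'$, and reverse the first $p$ indices, which multiplies the Pfaffian by $(-1)^{p(p-1)/2}$. The entries above the diagonal become $-\langle B_iB_j\rangle$ for $i<j$, $-\langle B_iB'_j\rangle$, and $\langle B'_iB'_j\rangle$ for $i<j$. These are the pair expectations of the field maps.
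\end{proof}

\subsection{Smoothness classes}
Fix $K\ge1$ and a finite set $\Omega\subset[-1,1]$ which contains $\pm1$. From now on, constants depend only on $r$, $K$ and $\Omega$. For a lead with data $J,n$ and for $\omega\in\Omega$, define
\[
m_\omega(h)=h^2+\int_{|x-\omega|\le h}J(x)\,dx,\qquad
\psi_\omega(\delta)=\inf_{0<h\le\delta}\frac{m_\omega(h)}{h^2}\ge1 .
\]

\begin{definition}\label{def:class}
A bath is \emph{piecewise smooth} if every lead has the following properties. We have $\int J\le K$. Both $F=Jn$ and $F=J(1-n)$ are of class $C^6$ on $[-1,1]\setminus\Omega$, and there they satisfy
\begin{equation}\label{eq:class}
|F^{(k)}(x)|\le K^{k+1}k!\,\psi_\omega(\delta)\,\delta^{1-k}\qquad(0\le k\le6),
\end{equation}
where $\omega$ is any point of $\Omega$ nearest to $x$ and $\delta=|x-\omega|$. The bath is \emph{piecewise analytic} if, in addition, derivatives of all orders exist and \eqref{eq:class} holds for all $k\ge0$.
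\end{definition}

\begin{remark}\label{rem:examples}\rm
Suppose that $J$ is real analytic off $\Omega$, and that on each side of each $\omega$ it has the form $\delta^\gamma(a(\delta)+b(\delta)\log\delta)$, with $\gamma>-1$ and $a,b$ analytic at $0$. Near $\omega$, the ratio $J/\delta$ is then either bounded or comparable to a decreasing function of $\delta$. In both cases $J=O(\delta\psi_\omega(\delta))$, and Cauchy's estimates give \eqref{eq:class} for $J$, for all $k$ and a suitable $K$. This covers flat and semicircular bands and the van Hove singularities of the linear and square lattices. Likewise, every $J\ge0$ which is $C^6$ up to the endpoints of each interval of $[-1,1]\setminus\Omega$ satisfies \eqref{eq:class} for $k\le6$.

The Fermi function $n(z)=(1+e^{\beta(z-x_F)})^{-1}$ is bounded by $2$ for $|\operatorname{Im}z|\le|\operatorname{Re}z-x_F|$. Hence $|n^{(k)}(x)|\le2^{k+1}k!\,|x-x_F|^{-k}$. If we include $x_F$ in $\Omega$, the densities above therefore give baths in the respective classes, with one $K$ for all $\beta\in[0,\infty]$.
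\end{remark}

The next lemma splits the correlation functions according to their frequencies. Moving the contour, as we do in the analytic case, is also the starting point of \cite{TVA}.

\begin{lemma}\label{lem:fourier}
Let $F=Jn$ or $F=J(1-n)$. There are entire functions $G_\omega$ with $\widehat F(u)=\sum_{\omega\in\Omega}e^{\ii\omega u}G_\omega(u)$ and a constant $C_1\ge1$ such that
\begin{equation}\label{eq:G}
|G_\omega^{(j)}(u)|\le C_1^{j+1}j!\,u^{-j}m_\omega(1/u)\qquad(u\ge1).
\end{equation}
This holds for $j\le3$ if the bath is piecewise smooth, and for all $j$ if it is piecewise analytic.
\end{lemma}
\begin{proof}
In the smooth case, fix a smooth partition of unity $(\chi_\omega)$ in which $\chi_\omega$ vanishes near $\Omega\setminus\{\omega\}$. Put $f(x)=(\chi_\omega F)(\omega+x)$ and $G_\omega=\widehat f$. At a fixed distance from $\Omega$ the right side of \eqref{eq:class} is bounded. Hence $|f^{(k)}(x)|\le C\psi_\omega(|x|)|x|^{1-k}$ for $x\ne0$ and $k\le6$.

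Let $0\le\eta\le1$ be smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Split $G_\omega^{(j)}(u)=\int(\ii x)^jf(x)e^{\ii xu}dx$ by means of $\eta(ux)$ and $1-\eta(ux)$. The first part is at most $u^{-j}m_\omega(1/u)$. On the support of the second part we have $\psi_\omega(|x|)\le4u^2m_\omega(1/u)$. Six integrations by parts bound it by
\[
Cu^{-6}\,u^2m_\omega(1/u)\int_{1/(2u)}^\infty x^{j-5}\,dx\le C'u^{-j}m_\omega(1/u)\qquad(j\le3).
\]

In the analytic case put $\kappa=1/(2K)$. By \eqref{eq:class}, $F$ extends holomorphically to the discs $|z-x|<\delta/K$, and $|F(z)|\le2K\psi_\omega(\delta)\delta$ for $|z-x|\le\kappa\delta$. Let $[x_-,x_+]$ be the set of points of $[-1,1]$ for which $\omega$ is a nearest point of $\Omega$. Define $G_\omega(u)$ as the integral of $F(z)e^{\ii(z-\omega)u}$ along the polygonal path through
\[
x_-+\ii\kappa|x_--\omega|,\quad x_-,\quad x_+,\quad x_++\ii\kappa|x_+-\omega| .
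\]
The vertical segments cancel in $\sum_\omega e^{\ii\omega u}G_\omega(u)$, so this sum is $\widehat F(u)$.

Fix $u\ge1$. On each side of $\omega$ with $|x_\pm-\omega|>1/u$, deform the path so that it leaves the real axis vertically at $\delta=1/u$ and then follows $x+\ii\kappa\delta$. The part on the real axis contributes at most $u^{-j}m_\omega(1/u)$ to $G^{(j)}_\omega(u)$. Each vertical segment contributes at most $(2/u)^jm_\omega(1/u)$. Each slanted segment contributes at most
\[
4Ku^2m_\omega(1/u)\int_0^\infty(2\delta)^j\delta e^{-\kappa\delta u}\,d\delta
=\frac{4K2^j(j+1)!}{\kappa^{j+2}}\,u^{-j}m_\omega(1/u).
\]
This proves \eqref{eq:G}.
\end{proof}

\subsection{Counting sets of small weight}
Let $s$ and $\theta$ be positive integers, and consider a set with $s\theta^v$ elements of weight $v$ for each $v\ge1$. The weight of a finite subset is the sum of the weights of its elements. Let $\vol_{s,\theta}(M)$ be the number of subsets of weight at most $M$. For $\theta=1$ this is the number of binary Walsh indices in dimension $s$ with Dick weight at most $M$. The first bound below, and the method of proof, are from \cite[Section~6.2]{Suz}.

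\begin{lemma}\label{lem:vol}
For $M\ge1$ we have $\vol_{s,1}(M)\le\exp(2\sqrt{sM})$ and $\vol_{s,8}(M)\le16^Me^s$.
\end{lemma}
\begin{proof}
For $0<X<1/\theta$,
\[
\vol_{s,\theta}(M)\le X^{-M}\prod_{v\ge1}(1+X^v)^{s\theta^v}
\le X^{-M}\exp\Bigl(\frac{s\theta X}{1-\theta X}\Bigr).
\]
For $\theta=1$, take $X=e^{-\sqrt{s/M}}$ and use $X/(1-X)\le1/\log X^{-1}$. For $\theta=8$, take $X=1/16$.
\end{proof}

\section{Simulation}\label{sec:sim}
An \emph{impurity} consists of a finite-dimensional Hilbert space $\cH_0$, a self-adjoint unitary $P$ (the parity), and the following operators on $\cH_0$:
\begin{itemize}
\item a piecewise constant Hamiltonian $H_0(t)$ and a density matrix $\rho_0$, both commuting with $P$;
\item couplings $S_1,\dots,S_r$ of norm at most $1$, anticommuting with $P$;
\item an observable $O$ of norm at most $1$.
\end{itemize}
Put $S_\lambda^+=S_\lambda$ and $S_\lambda^-=S_\lambda^*$. In the interaction picture of the bath, the evolution on $\cH_0\otimes\cH_B$ is given by $U(0)=1$ and
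\[
\ii U'(t)=(H_0(t)+V(t))U(t),\qquad V(t)=\sum_{\lambda=1}^r\sum_{e=\pm}S_\lambda^e\otimes c_\lambda^e(t).
\]
We want to compute $\langle O\rangle_T$ for the initial state $\sigma_0=\rho_0\otimes\sigma_B$.

The bath operators which anticommute with the impurity fermions are $P\otimes c_\lambda(f)$. Thus tunnelling between lead $\lambda$ and an impurity mode $d$ corresponds to $S_\lambda=Pd$. The Anderson model between two reservoirs has $\dim\cH_0=4$ and $r=4$, with one lead for each reservoir and spin. A Lipschitz $H_0(t)$ can be replaced by a piecewise constant one with polynomially many pieces, since this changes $U(T)$ by at most the $L^1$ distance between the Hamiltonians.

The time $T$ and the impurity data are given by rational real and imaginary parts. Let $N\ge2$ bound both their total bit length and $\sup_t\|H_0(t)\|$. The \emph{cost} of an algorithm is its number of bit operations. The bath enters only through the points of $\Omega$ and the one-dimensional integrals $\widehat F^{(j)}(u)$ and $G^{(j)}_\omega(u)$, with $j=O(\log(T/\eps))$ and $u=O(T)$. We assume that their binary digits can be read on request. In the piecewise smooth case we request only $O(\log(T/\eps))$ digits of each. Riemann sums supply these at polynomial cost if $J$ and $n$ can be evaluated efficiently and $J=O(\delta^{-\gamma})$ for some $\gamma<1$.

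We now write $\langle O\rangle_T$ as a functional of the bath correlations. Let $\cA=\{1,\dots,r\}\times\{+,-\}\times\{\sL,\sR\}$, and define
\[
\begin{aligned}
X_a\rho&=-\ii S_\lambda^e\rho,& Y_a(t)&=\sL(c_\lambda^e(t))&&\text{for }a=(\lambda,e,\sL),\\
X_a\rho&=\ii P\rho PS_\lambda^e,& Y_a(t)&=\sR(c_\lambda^e(t))&&\text{for }a=(\lambda,e,\sR).
\end{aligned}
\]
Put $\cL_0(t)\rho=-\ii[H_0(t),\rho]$ and $\cL(t)=\cL_0(t)+\sum_aX_a\otimes Y_a(t)$. An operator is \emph{even} or \emph{odd} if it commutes or anticommutes with $P\otimes P_B$, and in either case it is \emph{homogeneous}. We have
\begin{equation}\label{eq:sectors}
\cL(t)\sigma=-\ii(H_0+V)\sigma+\ii\sigma(H_0\pm V),
\end{equation}
with the upper sign for even and the lower sign for odd $\sigma$. Hence the flow of $\cL$ preserves the parity and the trace norm of homogeneous operators. On the even operator $\sigma_0$ it is the physical evolution.

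A \emph{kernel} is a family $E=(E_{ab})_{a,b\in\cA}$ of bounded measurable functions on $\{0\le t'<t<T\}$. Let $\|E\|_1$ and $\|E\|_\infty$ be the integral and the supremum of $\sum_{a,b}|E_{ab}(t,t')|$. With $\Phi$ the propagator of $\cL_0$, define
\begin{multline}\label{eq:Z}
\cZ(E)=\sum_{k\ge0}\ \sum_{a_1,\dots,a_k}\ \int_{T>t_1>\dots>t_k>0}
\Pf\bigl(E_{a_ia_j}(t_i,t_j)\bigr)\\
\times\tr\bigl(O\,\Phi(T,t_1)X_{a_1}\Phi(t_1,t_2)\cdots X_{a_k}\Phi(t_k,0)\rho_0\bigr)\,dt_1\cdots dt_k .
\end{multline}
The $k$-th term is at most $(4rT)^k(k-1)!!\,\|E\|_\infty^{k/2}/k!$. So the series converges, and $\cZ$ is continuous under bounded almost everywhere convergence. The Dyson series and Lemma~\ref{lem:wick} give
\begin{equation}\label{eq:D}
\langle O\rangle_T=\cZ(D),\qquad D_{ab}(t,t')=\langle Y_a(t)Y_b(t')\rangle .
\end{equation}
By \eqref{eq:pairs}, $D_{ab}$ vanishes unless $a$ and $b$ have the same lead $\lambda$ and opposite signs $e$ and $-e$. In that case
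\begin{equation}\label{eq:Dform}
D_{ab}(t,t')=\pm\widehat F(e(t-t')),\qquad F\in\{J_\lambda n_\lambda,\ J_\lambda(1-n_\lambda)\}.
\end{equation}

\section{Main results}\label{sec:main}
The first theorem contains the convergence and tractability results.

\begin{theorem}\label{thm:main}
Fix $r$, $K$ and $\Omega$. There are a constant $C$ and deterministic algorithms which, for every impurity, every $T\ge2$ and every $\eps\in(0,\frac12]$, compute $\langle O\rangle_T$ within $\eps$ at the following cost.
\begin{enumerate}
\item For piecewise analytic baths, the cost is at most
\[
(NT)^C\exp\Bigl(C\sqrt{\log T\,\log\eps^{-1}}\Bigr).
\]
\item For piecewise smooth baths, the cost is at most $(NT/\eps)^C$.
\end{enumerate}
\end{theorem}

By the first part, a cost $n\ge(NT)^{C'}$ achieves the error $\exp(-c(\log n)^2/\log T)$, for some constants $C',c>0$. This is the form of convergence found in \cite{Suz}, with $\log T$ in the role of the dimension. By Remark~\ref{rem:examples}, the theorem applies to the driven Anderson model with the usual bands at any fixed bias, uniformly in the temperatures of the reservoirs. No smallness of the interaction or of the coupling is assumed. We have not tried to make $C$ small.

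The second theorem shows that some smoothness is needed.

\begin{theorem}\label{thm:hard}
Let $0<\gamma<1$. Consider impurities with $\dim\cH_0=16$ and one lead, where $n=0$ and $J$ is an explicitly given piecewise linear function with $|J(x)-J(y)|\le|x-y|^\gamma$. If $\langle O\rangle_T$ can be computed deterministically within $1/10$ at a cost polynomial in $N$, $T$ and the length of the description of $J$, then $\mathrm{BQP}=\mathrm{P}$.
\end{theorem}

The exact threshold between one and six derivatives is left open. Theorem~\ref{thm:hard} is proved in the next section. Theorem~\ref{thm:main} follows from Corollaries~\ref{cor:conv} and~\ref{cor:trac}.

\section{Lower bounds}\label{sec:lower}
It is known that a finite free-fermion chain controlled at one end can perform quantum computation \cite{Bur}. We use the same principle, with narrow peaks of $J$ as memory cells and the qubit encoding of \cite{BK}.

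\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By increasing $\gamma$ we may assume that it is rational. Take a circuit with at most $q$ qubits and $q$ two-qubit gates. For $1\le j\le2q$ and $0<h<1/(4q+2)$ put
\[
\omega_j=\frac j{2q+1},\qquad J(x)=h^\gamma\sum_j\max\Bigl(0,1-\frac{|x-\omega_j|}h\Bigr).
\]
This function satisfies the H\"older condition, and each peak has integral $g^2$, where $g=h^{(1+\gamma)/2}$. Let $f_j$ be the restriction of $\sqrt J/g$ to the $j$-th peak, and put $b_j=P\otimes c(f_j)$. The impurity has four fermionic modes $d_1,\dots,d_4$, initially empty, and $S_1=Pd_1$. The $d_i$ and $b_j$ together satisfy the canonical anticommutation relations, and they annihilate the initial state. Moreover
\begin{equation}\label{eq:peaks}
\Bigl\|V(t)-g\sum_j\bigl(e^{\ii\omega_jt}b_j^*d_1+e^{-\ii\omega_jt}d_1^*b_j\bigr)\Bigr\|\le2\sqrt{2q}\,ght .
\end{equation}
We replace $V$ by this sum and use two kinds of steps.

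(a) In unit time, a suitable $H_0$ with $\|H_0\|\le\pi$ performs any prescribed unitary on $\cH_0$ which commutes with $P$. Neglecting the coupling causes an error $O(qg)$.

(b) Let $H_0=\omega_jd_1^*d_1$ for a time $\pi/(2g)$. In the frame rotating with $H_0$, the $j$-th term of the coupling is constant. On its own, it exchanges $d_1^*$ and $b_j^*$ up to known phases, and it fixes the other modes and the vacuum. The remaining terms oscillate with frequencies at least $1/(2q+1)$, so their sum has a primitive of norm $O(q^2g)$. The whole generator in this frame has norm $O(qg)$. One integration by parts in Duhamel's formula shows that neglecting the remaining terms causes an error $O(q^3g)$.

Encode the basis state $x\in\{0,1\}^q$ by applying $\prod_i(b_{2i-1}^*b_{2i}^*)^{x_i}$ to the vacuum. The factors commute. To perform a gate, move the four modes of its two qubits into the impurity by steps (b), separated by steps (a) which permute the impurity modes so that $d_1$ is empty again. Apply the gate by a step (a), and move the modes back. The known phases from both transfers are compensated in the step which applies the gate. At the end, move one mode of the output qubit to $d_1$ and take $O=d_1^*d_1$.

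There are $O(q)$ steps, so $T=O(q/g)$. Together with \eqref{eq:peaks}, this shows that $\langle O\rangle_T$ differs from the acceptance probability by
\[
O(q^4g+\sqrt q\,ghT^2)=O\bigl(q^4h^{(1+\gamma)/2}+q^3h^{(1-\gamma)/2}\bigr).
\]
Choose an inverse polynomial $h$, with $h$ and $h^\gamma$ rational, for which this is at most $1/40$. Rounding the times and matrices to $O(\log q)$ digits adds at most $1/40$. Then $N$ and $T$ are polynomial in $q$, and an approximation within $1/10$ distinguishes acceptance probabilities $\ge2/3$ from those $\le1/3$.
\end{proof}

\section{Upper bounds}\label{sec:upper}
We first bound the change of $\cZ$ under a perturbation of $D$. We then expand $D$ into weighted modes, discard the contributions of large weight, and evaluate what remains.

\subsection{Stability from the Pauli principle}
A \emph{source} is a bounded measurable function $\phi\colon[0,T)\to\bC^\cA$. Put $\|\phi\|_1=\sum_a\int|\phi_a|$. A source is \emph{elementary} if it has only one nonzero component $a=(\lambda,e,\cdot)$, and
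\[
\phi_a(t)=1_I(t)\int g(x)e^{\ii ext}J_\lambda(x)\,dx
\]
for an interval $I$ and some $g\in L^2(J_\lambda dx)$. Its \emph{price} is $4\|g\|_{L^2(J_\lambda dx)}$.

\begin{definition}
For a source $\phi$, let $\|\phi\|_*$ be the infimum of $\|\phi_0\|_1$ plus the sum of the prices of $\phi_1,\dots,\phi_k$, over all decompositions $\phi=\phi_0+\phi_1+\dots+\phi_k$ with $\phi_1,\dots,\phi_k$ elementary.

For sources $\alpha,\beta$, define the kernel
\[
(\alpha\wedge\beta)_{ab}(t,t')=\alpha_a(t)\beta_b(t')-\beta_a(t)\alpha_b(t').
\]
For a kernel $E$, let $\|E\|_*$ be the infimum of all $c$ such that $E$ is a bounded almost everywhere limit of finite sums $\sum_j\alpha_j\wedge\beta_j$ with $\sum_j\|\alpha_j\|_*\|\beta_j\|_*\le c$.
\end{definition}

Both quantities are seminorms. If the support of $\beta$ precedes that of $\alpha$, then $\alpha\wedge\beta$ equals $\alpha_a(t)\beta_b(t')$ for $t'<t$. Averaging $E$ over small dyadic squares off the diagonal therefore shows that
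\begin{equation}\label{eq:L1}
\|E\|_*\le\|E\|_1 .
\end{equation}
With $\|E\|_1$ in place of $\|E\|_*$, the next estimate is of the kind proved in \cite{MSHP,HLPZ}.

\begin{proposition}\label{prop:stab}
Every kernel $E$ satisfies $|\cZ(D+E)-\cZ(D)|\le e^{\|E\|_*}-1$. In particular, $|\cZ(D+E)|\le e^{\|E\|_*}$.
\end{proposition}
\begin{proof}
The second claim follows from the first, since $|\cZ(D)|\le1$. By the continuity of $\cZ$, it suffices to treat $E=\sum_{j=1}^p\phi_{2j-1}\wedge\phi_{2j}$ and to prove the bound $\prod_j(1+\|\phi_{2j-1}\|_*\|\phi_{2j}\|_*)-1$.

Let $\xi_1,\dots,\xi_{2p}$ generate an exterior algebra, on which they act by left multiplication. Put
\[
\zeta_a(t)=\sum_i\phi_{i,a}(t)\,\Theta\otimes\xi_i .
\]
Let $\chi$ be the linear functional which equals $1$ on the monomials $\prod_{j\in S}\xi_{2j-1}\xi_{2j}$, for $S\subset\{1,\dots,p\}$, and $0$ on the other ordered monomials. Take expectations by applying a map to $\sigma_B\otimes1$ and then applying $\tr\otimes\chi$. The $\zeta_a(t)$ obey Wick's formula with pair expectation $E$, and they anticommute with the field maps. By Lemma~\ref{lem:wick} and the expansion of the Pfaffian of a sum, the maps $Y_a(t)+\zeta_a(t)$ obey Wick's formula with pair expectation $D+E$. Hence $\cZ(D+E)=(\tr\otimes\chi)(O\sigma(T))$, where
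\begin{equation}\label{eq:sources}
\sigma'(t)=\Bigl(\cL(t)+\sum_aX_a\otimes\zeta_a(t)\Bigr)\sigma(t),\qquad\sigma(0)=\sigma_0\otimes1 .
\end{equation}
Let $\sigma_I$ be the coefficient of $\prod_{i\in I}\xi_i$ in $\sigma(T)$. The term $I=\emptyset$ gives $\cZ(D)$. It remains to show that the trace norm of $\sigma_I$ is at most $\prod_{i\in I}\|\phi_i\|_*$.

Since $\xi_i^2=0$, the coefficient $\sigma_I$ is multilinear in $(\phi_i)_{i\in I}$, and it does not depend on the other sources. We may therefore assume that the other sources vanish and that $I=I_0\sqcup I_1$, where $\phi_i$ is elementary for $i\in I_1$. We must bound $\sigma_I$ by the product of $\|\phi_i\|_1$ over $I_0$ and of the prices over $I_1$.

Let $i\in I_1$. By \eqref{eq:anti},
\[
\phi_{i,a}(t)=1_{[t_i,t_i')}(t)\,\{Y^{(i)},Y_a(t)\}\qquad\text{for all }a\in\cA,
\]
where $Y^{(i)}$ is $\sL(B)$ or $-\sR(B)$, and $B$ is $c_\lambda(\bar g\sqrt{J_\lambda})$ for $e=+$ and $c_\lambda(g\sqrt{J_\lambda})^*$ for $e=-$. The price is $4\|B\|$. The map $N_i=Y^{(i)}\Theta\otimes\xi_i$ has square zero. It commutes with $\cL_0$, with the $X_a$ and with all $\Theta\otimes\xi_{i'}$. Furthermore
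\[
(1\pm N_i)^{-1}Y_a(t)(1\pm N_i)=Y_a(t)\pm\{Y^{(i)},Y_a(t)\}\,\Theta\otimes\xi_i .
\]
Let $\mathcal M(t)$ be the time-ordered product of the factors $1+N_i$ with $t_i\le t$ and $1-N_i$ with $t_i'\le t$, later factors standing on the left. Let $\cL_1(t)$ be the generator in \eqref{eq:sources} with only the sources of $I_0$. The relations above show that the full generator is $\mathcal M(t)^{-1}\cL_1(t)\mathcal M(t)$. Thus $\mathcal M(t)\sigma(t)$ follows the flow of $\cL_1$, except that it is multiplied by $1+N_i$ at $t_i$ and by $1-N_i$ at $t_i'$. We recover $\sigma(T)$ by applying $\mathcal M(T)^{-1}$.

In this expression, each $\xi_i$ with $i\in I_1$ occurs in four factors $1\pm N_i$. Expand these factors, and expand the flow of $\cL_1$ about that of $\cL$ by Duhamel's formula. A contribution to $\sigma_I$ chooses one of four positions for each $i\in I_1$. For each $i\in I_0$ it chooses a time $t$ and an index $a$, and carries the coefficient $\phi_{i,a}(t)$. Up to sign, it is obtained from $\sigma_0$ by applying flows of $\cL$, the maps $X_a\otimes\Theta$ and the maps $Y^{(i)}\Theta$. All of these send homogeneous operators to homogeneous operators. By \eqref{eq:sectors}, their norms on such operators are at most $1$, $1$ and $\|B\|$, respectively. Summing and integrating over the choices gives the required bound.
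\end{proof}

The following lemma shows what is gained. For a flat band it gives $O(\sqrt\tau)$, whereas the $L^1$ norm is of order $\tau$.

\begin{lemma}\label{lem:pauli}
Let $I$ be an interval of length $\tau$, let $p$ be Lipschitz on $I$, and let $\omega\in\Omega$. Suppose that the only nonzero component $a=(\lambda,e,\cdot)$ of $\phi$ is the restriction of $1_I(t)e^{\ii e\omega t}p(t)$ to $[0,T)$. Then, with $m_\omega$ taken for the lead $\lambda$,
\[
\|\phi\|_*\le34\,\|p\|_{\BV}\,m_\omega(1/\tau)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Put $\Delta=[\omega-1/\tau,\omega+1/\tau]$ and $m=\int_\Delta J_\lambda$. If $m\le\tau^{-2}$, the claim follows from $\|\phi\|_*\le\|\phi\|_1\le\tau\sup|p|$.

Otherwise let $I=[t_0,t_1)$ have midpoint $t_c$, and put $g(x)=m^{-1}1_\Delta(x)e^{-\ii e(x-\omega)t_c}$. Its norm is $m^{-1/2}$, and $\int g(x)e^{\ii ext}J_\lambda(x)dx=e^{\ii e\omega t}h(t)$ with
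\[
h(t)=\frac1m\int_\Delta e^{\ii e(x-\omega)(t-t_c)}J_\lambda(x)\,dx .
\]
On $I$ we have $|h-1|\le\frac12$ and $|h'|\le1/\tau$. Hence $q=p/h$ satisfies $\|q\|_{\BV}\le6\|p\|_{\BV}$. The function $q$ is a uniform limit on $I$ of step functions $\sum_k\gamma_k1_{[u_k,t_1)}$ with $\sum_k|\gamma_k|\le\|q\|_{\BV}$. So $\phi$ is, up to an arbitrarily small error in $L^1$, a sum of elementary sources of total price at most $24\|p\|_{\BV}m^{-1/2}$. Finally $m\ge m_\omega(1/\tau)/2$.
\end{proof}

\subsection{Weighted modes}
Fix an odd integer $R\ge16C_1+1$ and put $L=\lceil\log_2T\rceil$. A \emph{node} is a pair $Q=(\ell,i)$, with level $0\le\ell\le L$ and $i\in\bZ$, whose \emph{span} $[i2^\ell,(i+R)2^\ell)$ meets $[0,T)$. Its children are those of $(\ell-1,2i)$ and $(\ell-1,2i+R)$ which are nodes. Their spans are halves of the span of $Q$. Since $R$ is odd, every node of level less than $L$ has exactly one parent. The nodes thus form $R$ trees, whose roots have level $L$. For $R=3$ this is the three lattice construction \cite{LN}.

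For $t'<t$ in $[0,T)$ put $d_\ell=\lfloor t/2^\ell\rfloor-\lfloor t'/2^\ell\rfloor$. Assign the pair $(t,t')$ to the node $(\ell,\lfloor t'/2^\ell\rfloor)$, where $\ell\ge0$ is least with $d_\ell<R$. Both times lie in the span of this node. Since $d_{\ell-1}\ge2d_\ell-1$, the \emph{region} assigned to a node is the intersection of $\{0\le t'<t<T\}$ with at most $4R$ disjoint dyadic squares. For $\ell=0$ these have side $\tau=1$. For $\ell\ge1$ they have side $\tau=2^{\ell-1}$, and on them
\begin{equation}\label{eq:sep}
t-t'\ge(R-1)\tau\ge16C_1\tau .
\end{equation}
This is the usual partition of the fast multipole method \cite{GR}. From now on put $\theta=1$ in the piecewise analytic case and $\theta=8$ in the piecewise smooth case.

\begin{proposition}\label{prop:modes}
There are an integer constant $C_2\ge1$ and a family of \emph{modes} $j$ with the following properties. Each mode has a node $Q_j$, an integer weight $\mu_j\ge1$, and two sources $\alpha_j,\beta_j$ supported in the span of $Q_j$. Each node has at most $C_2\theta^v$ modes of weight $v$. The kernels
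\[
(D_{Q,v})_{ab}(t,t')=\sum_{j:\,Q_j=Q,\ \mu_j=v}\alpha_{j,a}(t)\beta_{j,b}(t')
\]
vanish outside the region of $Q$, their sum over all $Q$ and $v$ is $D$, and
\[
\|D_{Q,v}\|_\infty\le C_28^{-v},\qquad\|D_{Q,v}\|_*\le C_28^{-v}.
\]
\end{proposition}
\begin{proof}
We treat each square $I\times I'$ and each pair $a,b$ in \eqref{eq:Dform} separately. We may assume $e=+$, since the other case follows by complex conjugation.

First let $\ell\ge1$. By Lemma~\ref{lem:fourier}, it is enough to expand the terms $e^{\ii\omega t}e^{-\ii\omega t'}G_\omega(t-t')$ one at a time. Put $m=m_\omega(1/\tau)\le K+1$. We claim that
\begin{equation}\label{eq:exp}
G_\omega(t-t')=\sum_jp_j(t)q_j(t'),\qquad
\sum_{\mu_j=v}\|p_j\|_{\BV}\|q_j\|_{\BV}\le Cm8^{-v}
\end{equation}
on $I\times I'$, with at most $2\theta^v$ terms of weight $v$.

In the analytic case, let $t_c$ be the midpoint of $I'$ and use the Taylor series
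\[
p_k(t)=\frac{\tau^k}{k!}G_\omega^{(k)}(t-t_c),\qquad
q_k(t')=\Bigl(\frac{t_c-t'}\tau\Bigr)^k,\qquad\mu_k=k+1\qquad(k\ge0).
\]
Then $\|q_k\|_{\BV}\le2$. By \eqref{eq:G}, \eqref{eq:sep} and $\binom{k+l}l\le2^{k+l}$,
\begin{equation}\label{eq:pk}
|p_k^{(l)}|\le C_1m\,l!\,8^{-k-l}\tau^{-l}.
\end{equation}
The cases $l=0,1$ give \eqref{eq:exp}.

In the smooth case, expand in $t'$ in the Faber--Schauder basis of $I'$. This basis consists of two affine functions and, for each $k\ge0$, of $2^k$ hat functions of height one. All have $\|q\|_{\BV}\le3$. The coefficients of the affine functions are the values at the endpoints, and have BV norm $O(m)$ in $t$. The coefficient of a hat function of generation $k$ is $-\frac12$ times a second difference with step $\tau2^{-k-1}$. By \eqref{eq:G} for $j=2,3$, its BV norm is $O(m4^{-k})$. Give the affine functions weight $1$ and generation $k$ weight $\lfloor k/3\rfloor+1$. Then \eqref{eq:exp} holds.

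Now let $\alpha_j$ have the single component $\pm1_Ie^{\ii\omega t}p_j$ at $a$, and let $\beta_j$ have the single component $1_{I'}e^{-\ii\omega t'}q_j$ at $b$. The signs of $a$ and $b$ are $+$ and $-$, so Lemma~\ref{lem:pauli} applies to both sources. It gives
\[
\|\alpha_j\|_*\|\beta_j\|_*\le34^2m^{-1}\|p_j\|_{\BV}\|q_j\|_{\BV}.
\]
The factor $m$ cancels against \eqref{eq:exp}. Since $I'$ precedes $I$, this proves the bound for $\|\cdot\|_*$. The bound for $\|\cdot\|_\infty$ follows directly from \eqref{eq:exp}.

For $\ell=0$, apply the same expansions to $\widehat F(t-t')$ itself. All its derivatives are bounded by $K$, so $\|D_{Q,v}\|_\infty=O(8^{-v})$. The region has bounded area, and \eqref{eq:L1} gives the other bound.
\end{proof}

\subsection{Truncation}
Put $\Gamma=e^{2C_2}$, and let $A$ be the least integer with $2^A\ge7\Gamma$. Let $M\ge A$ be the least integer with $2^M\ge16\max(C_2,R)/\eps$, and put
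\[
W=M+AL=O(\log(T/\eps)).
\]
We introduce a complex variable $z_Q$ for each node and set $D_z=\sum_{Q,v}z_Q^vD_{Q,v}$.

We first pass to finite rational data. Let all $|z_Q|\le4$. The regions are disjoint, so the modes of weight greater than $W$ contribute at most $T^2C_22^{-W}\le\eps/16$ to $\|D_z\|_1$. The other modes are $(T/\eps)^{O(1)}$ in number, their sources are uniformly bounded, and $4^W=(T/\eps)^{O(1)}$. We replace their sources by approximations $\tilde\alpha_j,\tilde\beta_j$, supported in the same spans, with uniform error $(\eps/T)^C$. For a large enough constant $C$, the kernel
\[
(E_z)_{ab}(t,t')=\sum_{\mu_j\le W}z_{Q_j}^{\mu_j}\,\tilde\alpha_{j,a}(t)\tilde\beta_{j,b}(t')
\]
then satisfies
\begin{equation}\label{eq:round}
\|E_z-D_z\|_1\le\eps/8\qquad\text{whenever all }|z_Q|\le4 .
\end{equation}

The approximations can be chosen to be rational polynomials of degree $O(W)$ on each cell of the grid $\theta^{-W}\bZ$. Indeed, on such a cell $q_j$ is a polynomial of degree at most $W$, and $|p_j^{(l)}|=O(l!\,8^{-l})$. The latter bound follows from \eqref{eq:pk}, from $|\widehat F^{(l)}|\le K$ at level $0$, and from $|G_\omega^{(l)}|\le K2^l$ in the smooth case. So rounded Taylor polynomials suffice, and they are computed from the data described in Section~\ref{sec:sim}.

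The function $\cZ(E_z)$ is entire in the finitely many variables $z_Q$. Write $\cZ(E_z)=\sum_wZ_wz^w$, where $w=(w_Q)$ runs over vectors of non-negative integers. For a set $\mathcal B$ of such vectors, put $Z(\mathcal B)=\sum_{w\in\mathcal B}Z_w$. A \emph{box} on a set $\mathcal S$ of nodes is a set of the form $\mathcal B=\{w: w_Q\in V_Q\text{ for }Q\in\mathcal S\}$. Its \emph{size} is
\[
\prod_{Q\in\mathcal S}\Bigl(\Gamma\sum_{v\in V_Q}4^{-v}\Bigr).
\]
The next lemma plays the part of the decay of Walsh coefficients. It is essential that the nodes outside $\mathcal S$ contribute no factor.

\begin{lemma}\label{lem:box}
For every box $\mathcal B$, the number $|Z(\mathcal B)|$ is at most twice the size of $\mathcal B$. Moreover, $|\sum_wZ_w-\langle O\rangle_T|\le\eps/4$.
\end{lemma}
\begin{proof}
Let $z_Q=1$ outside $\mathcal S$ and $|z_Q|\le4$ on $\mathcal S$. By \eqref{eq:L1}, \eqref{eq:round} and Proposition~\ref{prop:modes},
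\[
\|E_z-D\|_*\le\frac\eps8+|\mathcal S|\sum_{v\ge1}(4^v+1)C_28^{-v}\le\frac\eps8+2C_2|\mathcal S| .
\]
Here the triangle inequality extends to the infinite sum because its tails tend to zero in $\|\cdot\|_1$. Proposition~\ref{prop:stab} gives $|\cZ(E_z)|\le2\Gamma^{|\mathcal S|}$. Cauchy's estimate in the variables of $\mathcal S$ proves the first claim when each $V_Q$ is a single point, and summation gives the general case. For the second claim, take $\mathcal S=\emptyset$ and use $e^{\eps/8}-1\le\eps/4$.
\end{proof}

We say that $w$ is \emph{admissible at} a node $Q$ of level $\ell$ if the sum of $w$ over $Q$ and its ancestors is at most $M+A(L-\ell)$. Let $\mathcal W$ be the set of vectors which are admissible at every node.

\begin{proposition}\label{prop:trunc}
We have $|Z(\mathcal W)-\langle O\rangle_T|\le\eps/2$.
\end{proposition}
\begin{proof}
Say that a function of $w$ has size at most $c$ on a set of nodes if it is a finite sum $\sum_k\gamma_k1_{\mathcal B_k}$, where the boxes involve only these nodes and $\sum_k|\gamma_k|\operatorname{size}(\mathcal B_k)\le c$. Such bounds add under sums. They multiply under products of functions on disjoint sets of nodes.

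For a node $Q$ and an integer $m\ge A$, let $b_{Q,m}(w)=1$ if some downward path from $Q$, with $i\ge0$ edges, has $w$-sum greater than $m+Ai$. Otherwise let $b_{Q,m}(w)=0$. We show by induction on the level that $b_{Q,m}$ has size at most $2^{-m}$ on the subtree of $Q$. We have
\[
b_{Q,m}=1_{w_Q>m}+\sum_{v=0}^m1_{w_Q=v}\Bigl(1-\prod_{Q'\text{ child of }Q}(1-b_{Q',m-v+A})\Bigr).
\]
There are at most two children, and $m-v+A\ge A$. By the induction hypothesis, the bracket has size at most $3\cdot2^{-(m-v+A)}$. Thus $b_{Q,m}$ has size at most
\[
\Gamma4^{-m}+3\Gamma\,2^{-m-A}\sum_{v\ge0}2^{-v}\le7\Gamma\,2^{-m-A}\le2^{-m}.
\]

The indicator of $\mathcal W$ is the product of $1-b_{Q,M}$ over the $R$ roots. So $1-1_{\mathcal W}$ has size at most $(1+2^{-M})^R-1\le2R2^{-M}\le\eps/8$. The two assertions of Lemma~\ref{lem:box} complete the proof.
\end{proof}

\subsection{Evaluation}
We compute $Z(\mathcal W)$ by a system of differential equations similar to the hierarchical equations of motion \cite{JZY}. Discarding members of such a hierarchy according to a product of amplitudes is a known heuristic \cite{HCRM}.

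\begin{proposition}\label{prop:eval}
Put $s=C_2R(L+1)$. The number $Z(\mathcal W)$ can be computed within $\eps/2$ at a cost polynomial in $N$, $T$, $W$, $\theta^W$ and $\vol_{s,\theta}(RW)$.
\end{proposition}
\begin{proof}
Order the modes of weight at most $W$, and introduce an auxiliary fermionic annihilation operator $f_j$ for each of them. In the vacuum, the operators
\[
\sum_j\bigl(\tilde\alpha_{j,a}(t)f_j+z_{Q_j}^{\mu_j}\tilde\beta_{j,a}(t)f_j^*\bigr)
\]
obey Wick's formula with pair expectation $E_z$. Use them in place of $Y_a(t)$ in $\cL(t)$, and start from $\rho_0$ tensored with the vacuum. Let $y_{S,c}(t)$, an operator on $\cH_0$, be the coefficient of $z^c$ in the component where the set of occupied modes is $S$. With $X(\phi)=\sum_a\phi_aX_a$, we get
\begin{multline}\label{eq:ode}
y_{S,c}'=\cL_0y_{S,c}+\sum_{j\notin S}\pm X(\tilde\alpha_j(t))\,y_{S\cup\{j\},c}\\
+\sum_{j\in S}\pm X(\tilde\beta_j(t))\,y_{S\setminus\{j\},\,c-\mu_je_{Q_j}} .
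\end{multline}
Here the sign is $(-1)^{|\{i\in S:i<j\}|}$, $e_Q$ is a unit vector, and terms with a negative exponent vanish. Comparing the Dyson series with \eqref{eq:Z} gives $Z_w=\tr(Oy_{\emptyset,w}(T))$. Also, $y_{S,c}=0$ unless $\sum_{j\in S}\mu_j\le\sum_Qc_Q$.

Fix a time cell $[k,k+1)$ with an integer $0\le k<T$. A node is \emph{active} if its span contains the cell, and it is \emph{past} or \emph{future} otherwise. The active nodes form $R$ paths from the roots to level $0$. Ancestors of active nodes are active, and ancestors of past nodes are past or active. During the cell, only modes of active nodes have nonzero coefficients in \eqref{eq:ode}. Future nodes have exponent zero and no occupied modes.

A \emph{state} for this cell is a triple $(v,c,S)$ such that
\begin{itemize}
\item $v$ and $c$ are vectors on the active nodes, $0\le c\le v$, and $v$ is admissible at every active node;
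\item $S$ is a set of modes of active nodes, with $\sum_{j\in S}\mu_j\le\sum_Qc_Q$.
\end{itemize}
The vector $v$ prescribes the final exponents of the active nodes. Define
\[
x_{v,c,S}(t)=\sum_py_{S,(p,c,0)}(t),
\]
where the three blocks refer to past, active and future nodes, and $p$ runs over the vectors for which $(p,v)$ is admissible at every past node. The range of $p$ does not depend on $c$ or $S$, and the right side of \eqref{eq:ode} involves no exponent larger than $c$. Hence, for each $v$, the $x_{v,c,S}$ solve a closed system of the form \eqref{eq:ode} during the cell.

At time $0$ we have $x_{v,0,\emptyset}=\rho_0$, and the other components vanish. Consider a state $(v',c',S)$ at the beginning of the next cell. Its value is zero if $c'$ or $S$ involves a newly active node. Otherwise it is the sum of $x_{v,c,S}$ over the old states which satisfy $(v,c)=(v',c')$ on the nodes that stay active, and $c=v$ on the nodes that become past. This follows from the definition, because admissibility at the latter nodes is part of the definition of an old state. At the end,
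\[
Z(\mathcal W)=\sum_v\tr\bigl(Ox_{v,v,\emptyset}(T)\bigr).
\]

We count the states. Admissibility on the $R$ paths gives $\sum_Qv_Q\le RW$. The active nodes have at most $s\theta^u$ modes of weight $u$, so there are at most $\vol_{s,\theta}(RW)$ choices of $S$. The same bound holds for $v$ and for $c$, since each of their at most $s$ nonzero coordinates can be encoded by one element of the corresponding weight. Thus there are at most $\vol_{s,\theta}(RW)^3$ states. They can be listed by backtracking at polynomial cost per state.

It remains to solve the systems. Let $\Lambda$ bound their dimensions, the total number of polynomial pieces, the degrees and bit lengths of the coefficients, and the $\ell^1$ operator norms of the generators and of the maps between cells. We may take $\Lambda\ge W$ to be polynomial in the quantities of the statement. Any error is amplified by at most $e^{O(\Lambda^2)}$ during the whole computation. On one piece, $k$ Picard iterations give the propagator within $e^\Lambda\Lambda^k/k!$, and they require only multiplication and integration of rational polynomials. So $k=O(\Lambda^3)$ iterations on each piece, followed by rounding to $O(\Lambda^3)$ binary digits, give the accuracy $\eps/2$. The cost is polynomial in $\Lambda$.
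\end{proof}

\subsection{Convergence and tractability results}
Propositions~\ref{prop:trunc} and~\ref{prop:eval} compute $\langle O\rangle_T$ within $\eps$, with $s=O(\log T)$ and $W=O(\log T+\log\eps^{-1})$. For $\theta=1$, Lemma~\ref{lem:vol} gives
\[
\log\vol_{s,1}(RW)\le2\sqrt{sRW}=O\Bigl(\log T+\sqrt{\log T\,\log\eps^{-1}}\Bigr),
\]
and $\log W$ obeys the same bound. We obtain the first part of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:conv}
For piecewise analytic baths, $\langle O\rangle_T$ can be computed within $\eps$ at cost $(NT)^{O(1)}\exp(O(\sqrt{\log T\log\eps^{-1}}))$.
\end{corollary}

For $\theta=8$, both $8^W$ and $\vol_{s,8}(RW)\le16^{RW}e^s$ are polynomial in $T/\eps$. This gives the second part.

\begin{corollary}\label{cor:trac}
For piecewise smooth baths, $\langle O\rangle_T$ can be computed within $\eps$ at cost $(NT/\eps)^{O(1)}$.
\end{corollary}

\begin{remark}\rm
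The same bounds hold for the Green's functions $\tr(O_1(T)O_2(T')\sigma_0)$. Here $0\le T'\le T$, $O_i(t)=U(t)^*O_iU(t)$, and $O_1,O_2$ are contractions on $\cH_0$ which anticommute with $P$. Insert the map $\rho\mapsto O_2\rho P$ into $\Phi$ at time $T'$, and take $O=PO_1$. By \eqref{eq:sectors} and $P(H_0+V)P=H_0-V$, this produces the Green's function. The inserted map acts only on the impurity, is a contraction, and preserves homogeneity. All the proofs in this section therefore apply unchanged.
\end{remark}

\end{document}
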